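\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LTL}{\mathrm{LTL}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\U}{\mathbin{\mathsf{U}}}
\newcommand{\Si}{\mathbin{\mathsf{S}}}
\newcommand{\gJ}{\mathrel{\mathcal J}}
\newcommand{\gR}{\mathrel{\mathcal R}}
\newcommand{\gL}{\mathrel{\mathcal L}}
\DeclareMathOperator{\dom}{dom}

\title{Succinctness of counter-free automata\\ over linear temporal logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the cost of translating counter-free automata into linear temporal logic is singly exponential. This answers a question of Boker, Lehtinen and Sickert, who gave a triply exponential translation and observed that no superlinear lower bound was known. We exhibit deterministic automata with $n$ states over two letters that require formulas of length $2^{n-3}$, even if past operators and all Boolean connectives are allowed. Conversely, over any fixed alphabet, every counter-free deterministic automaton has a future formula of depth $O(n^2)$ and length $2^{O(n^2\log n)}$, and every counter-free nondeterministic automaton has one of length $2^{O(n^6)}$. These results hold on both finite and infinite words.
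\end{abstract}

\section{Introduction}

A property of the executions of a system can be specified by a temporal formula or by an automaton. Classical theorems say when the two methods are interchangeable: linear temporal logic ($\LTL$) defines exactly the languages of counter-free automata \cite{Kamp,MP71,GPSS,DG}. Equal expressive power, however, tells us little about the size of the specifications. The cost of passing from formulas to automata is well understood, since most verification algorithms begin with this step. Our subject is the cost of passing back.

\subsection{State of the art in translating automata}

On finite words, Wilke \cite{Wilke} translated counter-free deterministic automata into formulas of doubly exponential length. Maler and Pnueli \cite{MalerPnueli} used cascade decompositions to obtain formulas with past operators, whose length is put at doubly exponential in \cite{BLS}. For future formulas on infinite words, the first elementary bound is due to Boker, Lehtinen and Sickert \cite{BLS}. Their formulas have doubly exponential depth and triply exponential length. They point out that no non-linear lower bound is known and pose the problem of closing the gap. Their translation requires a deterministic automaton, and they note that the cost of determinizing while staying counter-free is also unknown.

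Exponential lower bounds for $\LTL$ are usually obtained by showing that a language needs large automata, as in Laroussinie et al.~\cite{LMS}. That route is closed when the automaton is the small object. In modal logic one can instead use the formula-size games of Adler and Immerman \cite{AI}, or the equivalent analysis of syntax trees of Grohe and Schweikardt \cite{GS}. With such a game, Fern\'andez-Duque and Iliev \cite{FI} proved that nested uses of the closure operator $\varphi\vee\Diamond\varphi$ cannot be expanded without exponentially many repetitions. Berkholz et al.~\cite{BKS} and Pfau \cite{Pfau} have since proved similar results for bi-implication in modal and branching-time logics. These three works use branching models. We adapt the idea of \cite{FI} to words.

\subsection{Twins on a linear order}

The argument of \cite{FI} uses recursively built pairs of \emph{twins}, models whose difference lies at the end of one \emph{critical branch}. Copies of critical parts are attached at other places in the models; we will call such copies \emph{decoys}. A modality that does not follow the critical branch closely enough is answered by a decoy, and the difference between the twins is lost. As a result, each level of the construction doubles the number of leaves that a formula needs.

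Our twins are words which differ in one critical block, with a decoy on either side. There are two obstacles. Words have no useful bisimulations, and Until can skip any distance. We deal with the first by replacing bisimilarity with indistinguishability by formulas with few occurrences of letters. For the second, we show that an Until either acts locally, or else it runs into a decoy and erases the difference.

The upper bounds need other tools, which come from semigroup theory. In both of our translations, an induction with exponentially many steps is arranged into polynomially many stages, and the steps within a stage are combined by halving.

\subsection*{Layout of the article}

Section \ref{SecLTL} fixes our conventions on formulas and automata, and Section \ref{SecExt} introduces the extended language for which the lower bound holds. Section \ref{SecTruth} collects three operations on words that preserve truth. The lower bound is proven in Section \ref{SecLower}. Section \ref{SecDet} translates deterministic automata and Section \ref{SecNondet} nondeterministic ones, which leads to our main result, Theorem \ref{TheoMain}. Section \ref{SecConc} lists the questions that remain.

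\section{Linear temporal logic and automata}\label{SecLTL}

\subsection{Syntax and semantics}

Fix a finite alphabet $\Sigma$. The formulas of $\LTL$ are given by
\[\varphi,\psi::=\top\mid\bot\mid a\mid\neg\varphi\mid\varphi\wedge\psi\mid\varphi\vee\psi\mid\X\varphi\mid\varphi\U\psi\qquad(a\in\Sigma).\]
They are evaluated at the positions $0,1,\ldots$ of a non-empty finite or infinite word $w=w_0w_1\cdots$. The atom $a$ holds at $i$ if $w_i=a$. The formula $\X\varphi$ holds at $i$ if $i+1$ is a position where $\varphi$ holds, and $\varphi\U\psi$ holds at $i$ if $\psi$ holds at some $j\geq i$ and $\varphi$ holds throughout $[i,j)$. We write $\F\varphi$ for $\top\U\varphi$ and $\G\varphi$ for $\neg\F\neg\varphi$. A formula \emph{defines} the set of words in which it holds at $0$.

\begin{definition}
The \emph{length} of a formula is the number of nodes of its syntax tree, and its \emph{weight} is the number of leaves labelled by letters. Its \emph{height} is the height of this tree, where a leaf has height $0$. Its \emph{depth} is the nesting depth of its temporal operators. A subformula is \emph{temporal} if its main operator is.
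\end{definition}

Length and depth are the measures used in \cite{BLS}. There $\Sigma=2^{AP}$ and the atoms are the elements of $AP$. This changes our upper bounds by a factor $O(|AP|)$, and our lower bound then holds with a single proposition.

\subsection{Counter-free automata}

On finite words, automata accept by final states. On infinite words, nondeterministic automata have a B\"uchi condition. Deterministic ones, which we assume complete, may have any Muller condition, that is, any condition on the set of states visited infinitely often.

\begin{definition}
An automaton is \emph{counter-free} if, whenever a power $u^j$ with $j\geq1$ labels a path from a state to itself, so does $u$. A finite monoid is \emph{aperiodic} if each element satisfies $x^j=x^{j+1}$ for large $j$. An automaton is \emph{aperiodic} if the relations that finite words induce on its states form an aperiodic monoid.
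\end{definition}

Counter-free automata are aperiodic. Indeed, for large $j$ a path labelled $u^j$ repeats a state between copies of $u$, so it can be lengthened by one copy. Thus the relations induced by $u^j$ eventually increase with $j$, and so they stabilize.

\section{The extended temporal language}\label{SecExt}

A lower bound on length could be an accident of the chosen primitives. To limit this risk we work with a richer language, whose closure properties will also be useful in the proof.

\begin{definition}
The language $\LTL^+$ has the letters, all Boolean connectives of all arities, and operators $\X^\varepsilon,\Y^\varepsilon,\U^\varepsilon,\Si^\varepsilon$ for each \emph{default} $\varepsilon\in\{0,1\}$. A \emph{stop} for a pair of formulas $(\alpha,\beta)$ is a position where $\neg\alpha\vee\beta$ holds. At position $i$,
\begin{itemize}
\item $\X^\varepsilon\alpha$ has the value of $\alpha$ at $i+1$, or $\varepsilon$ if there is no such position;
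\item $\alpha\U^\varepsilon\beta$ has the value of $\beta$ at the first stop $j\geq i$, or $\varepsilon$ if there is no such stop.
\end{itemize}
The operators $\Y^\varepsilon$ and $\Si^\varepsilon$ are the mirror images of these.
\end{definition}

Thus $\X=\X^0$ and $\U=\U^0$, while $\U^1$ is weak Until. Release, strict Until and their mirror images are definable without repeating an argument, so adding them would not affect weight.

\section{Truth-preserving operations on words}\label{SecTruth}

The \emph{trace} of a formula on a factor of a word is the string of its truth values at the positions of that factor. In this section, formulas may contain an auxiliary atom $\star$ of weight $0$, whose trace is prescribed along with the word.

\subsection{Restriction}

Let $w=uxv$, where $x$ is finite and non-empty, and suppose that $\star$ is constant on $x$. Given $\varphi\in\LTL^+$, define $\varphi^x$ by making the following changes, where all truth values refer to $w$.
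\begin{itemize}
\item Replace $\star$ by its value on $x$.
\item If $v$ is non-empty, give each $\X^\varepsilon\alpha$ as default the value of $\alpha$ at the first position of $v$, and give each $\alpha\U^\varepsilon\beta$ as default its own value there.
\item If $u$ is non-empty, treat the past operators in the same way, using the last position of $u$.
\end{itemize}
Weight and height are unchanged. An induction on $\varphi$ gives the following, since each new default is the value that the operator returns when its search leaves $x$.

\begin{lemma}\label{LemRestrict}
The trace of $\varphi$ on the factor $x$ of $w$ equals the trace of $\varphi^x$ on the word $x$.
\end{lemma}

\subsection{Replacement}

Fix $h\geq1$ until the end of Section \ref{SecLower}.

\begin{definition}
For non-empty finite words $x,y$, write $x\equiv_s y$ if every $\star$-free formula of $\LTL^+$ of height at most $h$ and weight at most $s$ has the same value at the first positions of $x$ and $y$, and the same value at their last positions.
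\end{definition}

\begin{lemma}\label{LemReplace}
Let $x\equiv_s y$, and let $\varphi$ have height at most $h$ and weight at most $s$. Suppose that $\star$ has the same traces on $u$ and $v$ in $uxv$ as in $uyv$, and a single constant value throughout $x$ and $y$. Then every subformula of $\varphi$ has the same traces on $u$ and $v$ in $uxv$ as in $uyv$.
\end{lemma}

\begin{proof}
We prove this by induction on the subformula $\theta$, together with $\theta^x=\theta^y$. Atoms and Boolean connectives are immediate. Let $\theta=\alpha\U^\varepsilon\beta$. Its trace on $v$ is determined by those of $\alpha$ and $\beta$, so it is the same in both words, and hence $\theta^x=\theta^y$. By Lemma \ref{LemRestrict} and $x\equiv_sy$, the formula $\theta$ has the same value at the first positions of the factors $x$ and $y$. This value and the traces of $\alpha,\beta$ on $u$ determine the trace of $\theta$ on $u$. For $\X^\varepsilon\alpha$ we argue likewise, using the value of $\alpha$ at these first positions. The past operators are symmetric.
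\end{proof}

\subsection{Pumping}

The next lemma is a form of the familiar fact that temporal formulas cannot count repetitions (compare \cite{Wolper}).

\begin{lemma}\label{LemPump}
Let $z$ be a non-empty finite word and $\theta$ a $\star$-free formula of height at most $g$. There are bit strings $\lambda,\pi,\kappa$ of lengths $g|z|$, $|z|$, $g|z|$ such that, for all $L>2g$, the trace of $\theta$ on $z^L$ is $\lambda\pi^{L-2g}\kappa$.
\end{lemma}

\begin{proof}
We use induction on $g$; atoms are clear. The arguments of $\theta$ have the same traces on all of the $L-2g+2$ central copies of $z$, and these traces, like those on the outer copies, are independent of $L$. This settles the Boolean connectives, $\X^\varepsilon$ and $\Y^\varepsilon$.

Let $\theta=\alpha\U^\varepsilon\beta$. If the central copies contain a stop, the value of $\theta$ at the start of each is decided within that copy. If they do not, it is the value just after the last central copy, or the default if the word ends there. Either way, it is the same for all central copies and all $L$. The trace of $\theta$ on a copy other than the final one is determined by the traces of $\alpha,\beta$ on it and the value of $\theta$ at the start of the next. Hence all central copies except possibly the last carry the same trace, and no trace depends on $L$. The case of $\Si^\varepsilon$ is symmetric.
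\end{proof}

\section{Exponential succinctness of automata over formulas}\label{SecLower}

Our lower bound concerns bracket words of bounded nesting. The \emph{balance} of a finite word over $\{a,b\}$ is its number of $a$'s minus its number of $b$'s.

\begin{definition}
For $n\geq1$, let $D_n$ be the set of non-empty finite words of balance $0$ all of whose prefixes have balance in $[0,n]$. Let $D^\infty_n$ be the set of infinite words all of whose prefixes have balance in $[0,n]$.
\end{definition}

Both languages are accepted by a deterministic automaton whose states are $0,\ldots,n$ and a rejecting sink. It is counter-free: if $u^j$ loops on a state other than the sink, then $u$ has balance $0$ and avoids the sink, so $u$ loops there too. Let us first see how these languages can be defined.

\begin{proposition}\label{PropDyck}
$D_n$ is defined by an $\LTL$ formula of length $O(3^n)$ with $O(n)$ distinct subformulas.
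\end{proposition}

\begin{proof}
We transcribe the well-known decomposition of a bounded counter into flip-flops. Put $\alpha_0=a$, $\beta_0=b$ and
\[\theta_k=(\neg\alpha_k)\U\beta_k,\qquad\alpha_{k+1}=\alpha_k\wedge\neg\X\theta_k,\qquad\beta_{k+1}=\beta_k\wedge\X\theta_k.\]
Reading truth values as numbers, we have $\theta_k-\X\theta_k=(\beta_k-\alpha_k)-(\beta_{k+1}-\alpha_{k+1})$ at each position. Let $-H_i$ be the balance of the suffix starting at $i$. Summing gives
\[H_i=\sum_{k<n}\theta_k(i)+\sum_{j\geq i}\big(\beta_n(j)-\alpha_n(j)\big).\]
If $\alpha_n\vee\beta_n$ never holds, then every $H_i$ lies in $[0,n]$. Otherwise $H_i\in\{-1,n+1\}$ at the last position $i$ where it holds. So $\G\neg(\alpha_n\vee\beta_n)\wedge\bigwedge_{k<n}\neg\theta_k$ defines $D_n$.
\end{proof}

Each level of this formula repeats the previous one. We will show that exponentially many repetitions are necessary.

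\begin{theorem}\label{TheoLower}
Every formula of $\LTL^+$ that defines $D_n$ or $D_n^\infty$ has weight at least $2^{n-1}$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The words $Z_k$, $A_k$ and $B_k$}

Put $R=5^hh$ and $N=3R$. The following words resemble those used to separate the levels of the dot-depth hierarchy \cite{BK}.

\begin{definition}
Let $Z_0=(ab)^{h+1}$, $A_0=Z_0a$ and $B_0=Z_0b$. Given $Z_k,A_k,B_k$, put $V_k=Z_k^NA_kZ_k^NB_kZ_k^N$ and
\[Z_{k+1}=V_kZ_kV_k,\qquad A_{k+1}=V_kA_kV_k,\qquad B_{k+1}=V_kB_kV_k.\]
\end{definition}

\begin{lemma}\label{LemBalance}
The words $Z_k,A_k,B_k$ have balances $0,1,-1$. Their prefixes have balances in $[0,k+1]$, $[0,k+2]$ and $[-1,k+1]$, respectively.
\end{lemma}

\begin{proof}
This is clear for $k=0$. If it holds for $k$, then $V_k$ has balance $0$ and its prefixes have balances in $[0,k+2]$, because its factor $B_k$ is entered at balance $1$. The claim for $k+1$ follows.
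\end{proof}

\subsection{The lower bound on weight}

The next lemma is the heart of the argument.

\begin{lemma}\label{LemDouble}
Suppose that $Z\equiv_sA\equiv_sB$, and let $V=Z^NAZ^NBZ^N$. Then $VZV\equiv_{2s+1}VAV\equiv_{2s+1}VBV$.
\end{lemma}

\begin{proof}
Fix $C\in\{A,B\}$. It suffices to compare the \emph{twins}
\begin{align*}
w&=Z^NAZ^NBZ^N\;\;Z\;\;Z^NAZ^NBZ^N,\\
w'&=Z^NAZ^NBZ^N\;\;C\;\;Z^NAZ^NBZ^N.
\end{align*}
We view each as a sequence of $L=6N+5$ \emph{blocks}, named $Z$, $A$ or $B$. The middle block is \emph{critical}, and the blocks named $C$ in the two copies of $V$ are the \emph{decoys}. A block is \emph{inner} if it has at least $h$ blocks on each side.

The \emph{$r$-window} of a block is the sequence of $2r+1$ names centred on it, padded with blanks beyond the ends of the word. The block is \emph{$r$-plain} if this window is $Z^{2r+1}$. A formula is \emph{$r$-local} if it has the same trace on any two blocks with the same $r$-window, whether they lie in the same twin or not.

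Let $\varphi$ have height at most $h$ and weight at most $2s+1$. Call a node of its syntax tree \emph{light} if the subformula there has weight at most $s$, and \emph{heavy} otherwise. If $\varphi$ is light, we are done by Lemma \ref{LemReplace}. Otherwise, since no node has two heavy daughters, the heavy nodes form a path $\psi_0,\ldots,\psi_m=\varphi$ with $m\leq h$, where $\psi_0$ has no heavy daughter.

\medskip\noindent{\sc Claim 1.} \emph{A light subformula $\theta$ of $\varphi$ is $h$-local. If it is constant on an $h$-plain block, then it has that constant value on all inner blocks of both twins.}

\smallskip
Each twin arises from $Z^L$ by replacing blocks one at a time. By Lemma \ref{LemReplace}, the subformulas of $\theta$ have the same traces on blocks named $Z$ as they have in $Z^L$. By Lemma \ref{LemPump}, each of them has a single trace on all inner blocks of $Z^L$. Now, every block $x$ named $A$ or $B$ has inner neighbours named $Z$. So the restriction $\theta^x$ is one and the same formula $\theta'$ for all such blocks, and also for the middle block of $Z^L$. By Lemma \ref{LemRestrict}, the trace of $\theta$ on any inner block is therefore the trace of $\theta'$ on the corresponding word $Z$, $A$ or $B$. A block that is not inner is named $Z$, and its $h$-window determines its index. Hence $\theta$ is $h$-local.

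Since $\theta$ is a proper subformula, $\top\U\theta'$ and $\theta'\U^1\bot$ have height at most $h$, and their weight is at most $s$. At the first position they say that $\theta'$ holds somewhere and everywhere, respectively. Thus if $\theta'$ is constant on $Z$, it has the same constant value on $A$ and $B$.

\medskip\noindent{\sc Claim 2.} \emph{Let $h\leq r\leq R$, and let the arguments of $\psi$ be $r$-local. Then $\psi$ is $5r$-local, unless it is $\alpha\U^\varepsilon\beta$ or $\alpha\Si^\varepsilon\beta$ and the $r$-plain blocks contain no stop for $(\alpha,\beta)$.}

\smallskip
Atoms and Boolean connectives are clear, and $\X^\varepsilon,\Y^\varepsilon$ increase the radius by at most one. Suppose that $\psi=\alpha\U^\varepsilon\beta$ and that the $r$-plain blocks contain a stop. As $N\geq2r+1$, at most $2r+1$ consecutive blocks fail to be $r$-plain. So a search starting in a given block meets a stop, or the end of the word, within the next $2r+2$ blocks. The trace of $\psi$ on the given block is then determined by its $(3r+2)$-window. The case of $\Si^\varepsilon$ is symmetric.

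\medskip\noindent{\sc Claim 3.} \emph{If a heavy node $\psi$ falls under the exception in Claim 2, then $\psi$ has the same traces on the two copies of $V$ in $w$ as in $w'$, and a single constant value on both critical blocks.}

\smallskip
By symmetry, let $\psi=\alpha\U^\varepsilon\beta$. Then $\alpha\wedge\neg\beta$ holds throughout the $r$-plain blocks. At least one of $\alpha,\beta$ is light. If $\alpha$ is light, then by Claim 1 it is true on all inner blocks, so $\beta$ is true at every stop in an inner block. If $\beta$ is light, it is false on all inner blocks. In either case, $\beta$ has the same value $\delta_0$ at all stops in inner blocks.

Let $I$ consist of the $2r+1$ blocks centred on the critical one. Outside $I$, corresponding blocks of the twins have the same $r$-window, so $\alpha$ and $\beta$ agree there. Hence $\psi$ agrees in the twins to the right of $I$. Let $\delta$ be its value at the first position after $I$.

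In $w$, the blocks of $I$ are $r$-plain, so $\psi$ has value $\delta$ throughout $I$. The same holds in $w'$ if $I$ contains no stop. Suppose it contains one. The blocks of $I$ in $w'$ have the same $r$-windows as the $2r+1$ blocks centred on the right-hand decoy, so the latter contain a stop too. They are inner and lie to the right of $I$. The first stop after $I$ is therefore in an inner block, and $\delta=\delta_0$. The stops within $I$ also return $\delta_0$, so once again $\psi$ has value $\delta$ throughout $I$. It follows that $\psi$ agrees in the twins to the left of $I$ as well. This proves the claim.

\medskip
Now follow the heavy path upwards, applying Claim 2 to $\psi_j$ with $r=5^jh$. The light arguments are $r$-local by Claim 1. If the exception never occurs, then $\varphi$ is $5R$-local. Since $V$ has more than $5R$ blocks, $\varphi$ has the same traces on the first blocks of the twins, and likewise on the last.

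Otherwise, let $\psi_j$ be the first exception. Replace this node of $\varphi$ by $\star$, and give $\star$ the trace of $\psi_j$ in each twin. The resulting formula has weight at most $(2s+1)-(s+1)=s$. By Claim 3, Lemma \ref{LemReplace} applies to it with $u=v=V$, $x=Z$ and $y=C$. So again $\varphi$ agrees in the twins at their first positions and at their last.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoLower}]
Let $\varphi$ have weight less than $2^{n-1}$, and choose $h\geq1$ bounding its height. A formula of weight $0$ has the same trace on a word $x$ as on $a^{|x|}$. Hence $Z_0\equiv_0A_0\equiv_0B_0$ by Lemma \ref{LemPump}. By Lemma \ref{LemDouble} and induction, $Z_k\equiv_{2^k-1}A_k\equiv_{2^k-1}B_k$ for all $k$.

Let $v$ be empty in the finite case and $(ab)^\omega$ in the infinite case. By Lemma \ref{LemReplace}, $\varphi$ has the same value at the start of $abZ_{n-1}v$ and of $abB_{n-1}v$. By Lemma \ref{LemBalance}, the first word is in the language and the second is not.
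\end{proof}

\section{Translating deterministic automata}\label{SecDet}

We now show that one exponential is enough.

\begin{theorem}\label{TheoDet}
Every counter-free deterministic automaton with $n\geq2$ states, on finite or infinite words, is equivalent to an $\LTL$ formula of depth $O(n^2)$ and length $|\Sigma|\cdot2^{O(n^2\log n)}$, with $O(n^5)$ distinct temporal subformulas.
\end{theorem}

As in \cite{Wilke}, we reduce the number of states that have to be followed. Ordering sets of states by reachability comes from the holonomy decomposition \cite{Eilenberg,MalerPnueli}. The saving comes from crossing this order in $n$ doubling steps.

Let $Q$ be the set of states. Partial maps on $Q$ act on the right and are composed from left to right. The \emph{rank} of a map is the size of its image. Let $M$ consist of all restrictions of maps induced by finite words, including the empty word, together with all partial maps of rank at most $1$. This is a monoid, and counter-freeness gives
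\begin{equation}\label{EqCF}
\text{if $m\in M$ permutes a set $P\subseteq Q$, then $m$ fixes $P$ pointwise.}
\end{equation}

Consider infinite sequences $a_0a_1\cdots$ of elements of $M$. For the moment, our atoms are the statements $[p\mapsto q]$, true at $i$ when $pa_i=q$. A state $q$ \emph{survives from $i$} if $qa_i\cdots a_j$ is defined for all $j\geq i$. Theorem \ref{TheoDet} will follow from the next proposition.

\begin{proposition}\label{PropLive}
For each $q\in Q$ there is a formula $\mathsf{Live}_q$ that holds at $i$ if and only if $q$ survives from $i$. It has depth $O(n^2)$, length $2^{O(n^2\log n)}$ and $O(n^4)$ distinct temporal subformulas.
\end{proposition}

\subsection{Guides}

A guide looks ahead far enough to see some runs merge or die.

\begin{definition}
A \emph{$k$-guide} for $a_0a_1\cdots$ is a sequence $\nu_0,\nu_1,\ldots$ of elements of $M$ of rank at most $k$ such that, for all $i$,
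\begin{enumerate}
\item[(G1)] $a_i\nu_{i+1}\in\nu_iM$, and
\item[(G2)] every state that survives from $i$ belongs to $\dom\nu_i$.
\end{enumerate}
\end{definition}

The sequence of identity maps is an $n$-guide. Let $(\nu_i)$ be a $k$-guide, and let $P_i$ be the image of $\nu_i$. By (G1), there is a unique partial map $\gamma_i$ with domain contained in $P_i$ such that
\[\nu_i\gamma_i=a_i\nu_{i+1}.\]
It belongs to $M$ and its image is contained in $P_{i+1}$. Call $i$ a \emph{break} if $a_i\nu_{i+1}$ has rank less than $k$. If $i$ is not a break, then $\gamma_i$ is a bijection from $P_i$ onto $P_{i+1}$.

Fix a total constant map $c\in M$, and define
\[\nu'_i=\begin{cases}a_i\cdots a_t\nu_{t+1}=\nu_i\gamma_i\cdots\gamma_t&\text{if $t$ is the first break with $t\geq i$,}\\ \nu_ic&\text{if there is no such break.}\end{cases}\]

\begin{lemma}\label{LemGuide}
If $k\geq2$, then $(\nu'_i)$ is a $(k-1)$-guide.
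\end{lemma}

\begin{proof}
The bound on the rank is clear. If $q$ survives from $i$, then $qa_i\cdots a_t$ survives from $t+1$, so (G2) is inherited. For (G1), note that $\nu'_{i+1}\in\nu_{i+1}M$. If $i$ is a break, this gives $a_i\nu'_{i+1}\in a_i\nu_{i+1}M=\nu'_iM$. If $i$ is not a break but a later position is, then $a_i\nu'_{i+1}=\nu'_i$. If there is no break from $i$ on, then $a_i\nu'_{i+1}=\nu_i\gamma_ic=\nu_ic=\nu'_i$, because $\gamma_i$ is defined on all of $P_i$.
\end{proof}

\subsection{Defining the next guide}

Suppose that a guide has been assigned to every input sequence. Formulas $\mathsf N_{p,q}$ \emph{define} it if $\mathsf N_{p,q}$ holds at $i$ exactly when $p\nu_i=q$. We use the same terminology for other sequences of partial maps.

\begin{lemma}\label{LemStep}
If $(\nu_i)$ is defined by formulas of length at most $\lambda$ and depth at most $d$, then $(\nu'_i)$ is defined by formulas of length $n^{O(n)}\lambda$ and depth $d+O(n)$, using $O(n^3)$ new temporal subformulas.
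\end{lemma}

\begin{proof}
For $P\subseteq Q$, put $PM=\{Pm:m\in M\}$ and $\rho(P)=2^n-|PM|$, so that $0\leq\rho(P)<2^n$. If $i$ is not a break, then $P_{i+1}M\subseteq P_iM$, and so $\rho(P_i)\leq\rho(P_{i+1})$. For $0\leq j\leq n$, call $t$ a \emph{$j$-checkpoint} if it is a break or
\[\lfloor\rho(P_t)/2^j\rfloor\neq\lfloor\rho(P_{t+1})/2^j\rfloor.\]
Every $(j+1)$-checkpoint is a $j$-checkpoint, and the $n$-checkpoints are exactly the breaks. Put $\Gamma^j_i=\gamma_i\cdots\gamma_t$, where $t$ is the first $j$-checkpoint with $t\geq i$; if there is none, let $\Gamma^j_i$ be the empty map. We construct formulas $\mathsf T^j_{p,q}$ defining $(\Gamma^j_i)$.

Any property of the triple $(\nu_i,a_i,\nu_{i+1})$ is a Boolean combination of the formulas $\mathsf N_{p,q}$, $[p\mapsto q]$ and $\X\mathsf N_{p,q}$. There are at most $(n+1)^{3n}$ triples, so a disjunctive normal form has length $n^{O(n)}\lambda$. This gives formulas for `$p\in P_i$' and `$p\gamma_i=q$', and a formula $\sigma_j$ for `$i$ is a $j$-checkpoint'. The formula
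\[\mathsf{At}_j(\theta)=(\neg\sigma_j)\U(\sigma_j\wedge\theta)\]
says that there is a $j$-checkpoint from here on and that $\theta$ holds at the first one.

\medskip\noindent{\sc Base case.} Let $t$ be the first $0$-checkpoint with $t\geq i$. Then $\gamma_i\cdots\gamma_{t-1}$ maps $P_i$ bijectively onto $P_t$, and $\rho(P_i)=\rho(P_t)$. Hence $P_tM=P_iM$, so $P_tm=P_i$ for some $m\in M$. If $m'\in M$ is any element with $P_im'=P_t$, then $m'm$ fixes $P_i$ pointwise by \eqref{EqCF}. Thus all such $m'$ have the same restriction $\tau(P_i,P_t)$ to $P_i$, and
\[\Gamma^0_i=\tau(P_i,P_t)\,\gamma_t.\]
So $\Gamma^0_i$ is a function of $P_i$, $P_t$ and $\gamma_t$. We read the last two by applying $\mathsf{At}_0$ to the $O(n^2)$ formulas that describe them. If $t$ does not exist, these readings are all false and describe the empty map, as required. A disjunctive normal form now gives $\mathsf T^0_{p,q}$, of length $n^{O(n)}\lambda$ and depth at most $d+2$.

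\medskip\noindent{\sc Inductive step.} Let $t$ be the first $j$-checkpoint with $t\geq i$. If it is a $(j+1)$-checkpoint, then $\Gamma^{j+1}_i=\Gamma^j_i$. Otherwise $t$ is not a break, and $\lfloor\rho/2^j\rfloor$ rises there from some $2x$ to $2x+1$. The next $j$-checkpoint is either a break or raises this number further, so it is a $(j+1)$-checkpoint. Hence $\Gamma^{j+1}_i=\Gamma^j_i\Gamma^j_{t+1}$; if there is no next $j$-checkpoint, both sides are empty. We may therefore set
\[\mathsf T^{j+1}_{p,q}=\big(\mathsf T^j_{p,q}\wedge\mathsf{At}_j(\sigma_{j+1})\big)\vee\bigvee_{r\in Q}\Big(\mathsf T^j_{p,r}\wedge\mathsf{At}_j\big(\neg\sigma_{j+1}\wedge\X\mathsf T^j_{r,q}\big)\Big),\]
which is also correct when $t$ does not exist.

\medskip
Each of these $n$ steps multiplies our bound on length by $O(n)$, adds $2$ to the depth, and introduces $O(n^2)$ temporal subformulas. Finally, $\nu'_i$ equals $\nu_i\Gamma^n_i$ where $\F\sigma_n$ holds and $\nu_ic$ elsewhere, so it is defined by a Boolean combination of $O(n)$ of the formulas already built.
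\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLive}]
Starting with the identity maps, apply Lemmas \ref{LemGuide} and \ref{LemStep} a total of $n-1$ times. This defines a $1$-guide $(\nu_i)$ within the stated bounds. We claim that $q$ survives from $i$ if and only if $q\in\dom\nu_i$ and $a_j\nu_{j+1}$ is non-empty for all $j\geq i$. Necessity follows from (G2). Conversely, if $a_j\nu_{j+1}=\nu_j\gamma_j$ is non-empty, then it has the same domain as $\nu_j$, since $\nu_j$ has rank at most $1$. So $a_j$ maps all of $\dom\nu_j$ into $\dom\nu_{j+1}$, and $q$ survives by induction. The condition is expressed with one further $\G$ applied to a property of $(a_j,\nu_{j+1})$.
\end{proof}

\subsection{Acceptance conditions}

\begin{proof}[Proof of Theorem \ref{TheoDet}]
Let $w$ be infinite, let $\delta_i$ be the map induced by $w_i$, and fix $f\in Q$. First take $a_i$ to be $\delta_i$ restricted to $Q\setminus\{f\}$. Each atom $[p\mapsto q]$ is then a disjunction of letters. Substituting these into $\mathsf{Live}_p$ gives a formula $\mathsf{Avoid}^f_p$, which says that the run starting here in $p$ never visits $f$.

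Next take $a_i$ to be $\delta_i$ restricted to those $p$ for which $\mathsf{Avoid}^f_p$ fails at $i$. Now $[p\mapsto q]$ is the conjunction of $\neg\mathsf{Avoid}^f_p$ with a disjunction of letters. With this substitution, and with $q_0$ the initial state, $\mathsf{Live}_{q_0}$ says that the run visits $f$ infinitely often. Any Muller condition is a Boolean combination of these $n$ formulas with at most $n2^n$ occurrences of them. The bounds follow from Proposition \ref{PropLive}.

If $w$ is finite, take $a_i=\delta_i$, except that at the last position we restrict $\delta_i$ to the states that it sends to final states. Continue the sequence with identity maps. Then $w$ is accepted if and only if $q_0$ survives from $0$. Apply Lemma \ref{LemRestrict} to restrict $\mathsf{Live}_{q_0}$ to the first $|w|$ positions. Since there are no past operators, the new defaults depend only on the tail of identity maps, and not on $w$. We remove them using
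\[\X^1\alpha\equiv\neg\X\neg\alpha,\qquad\alpha\U^1\beta\equiv\neg\big((\neg\beta)\U(\neg\alpha\wedge\neg\beta)\big).\]
This multiplies the length by $2^{O(n^2)}$ and increases neither the depth nor the number of distinct temporal subformulas. Lastly, each $[p\mapsto q]$ is expressed using letters and $\X\top$.
\end{proof}

\begin{remark}\label{RemDAG}
On finite words, the construction combines polynomially many temporal operators with polynomially many Boolean functions. Each function has polynomially many arguments and can be evaluated in polynomial space from these and the automaton, since $\rho$ and $\tau$ reduce to reachability between sets or tuples of states. If $\mathrm{PSPACE}\subseteq\mathrm{P/poly}$, we thus obtain formulas whose number of distinct subformulas is polynomial in $n$ and $|\Sigma|$. A superpolynomial lower bound for that measure, in place of length, would therefore prove $\mathrm{PSPACE}\not\subseteq\mathrm{P/poly}$.
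\end{remark}

\section{Succinctness with nondeterminism}\label{SecNondet}

Determinizing first would cost at least a second exponential, so we work directly with a finite aperiodic monoid $M$. Put $\mu=|M|$; we may assume $\mu\geq2$.

\subsection{Ideals and idempotents}

Write $x\leq_{\mathcal J}y$, $x\leq_{\mathcal R}y$ or $x\leq_{\mathcal L}y$ when $x$ belongs to $MyM$, $yM$ or $My$, respectively, and write $\gJ,\gR,\gL$ for the induced equivalences. An \emph{ideal} is a possibly empty set closed downwards under $\leq_{\mathcal J}$. We use two standard facts about finite aperiodic monoids \cite{Pin}:
\begin{enumerate}
\item[(F1)] If $x\gJ y$ and $x\leq_{\mathcal R}y$, then $x\gR y$; likewise for $\gL$.
\item[(F2)] If $x\gR y$ and $x\gL y$, then $x=y$.
\end{enumerate}
In particular, $M\setminus\{1\}$ is an ideal. Let $\ell(M)$ be the largest number of elements in a strict $\leq_{\mathcal J}$-chain of idempotents.

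\begin{theorem}[Jecker \cite{Jecker}]\label{TheoJecker}
If $M$ is a submonoid of the monoid of $d\times d$ Boolean matrices, then $\ell(M)\leq(d^2+d+2)/2$.
\end{theorem}

Jecker computes this value for the full matrix monoid. He also shows that $\ell(M)$ is the largest $\ell$ for which $(\{1,\ldots,\ell\},\max)$ embeds in $M$, so the bound passes to submonoids. Induction on $\ell(M)$ has been used by Gimbert et al.~\cite{GMT} to obtain shallow factorizations of words. Here we need factorizations that a future formula can locate.

\subsection{Templates}

Assume for now that $\Sigma\subseteq M$. For positions $i\leq j$ of a finite or infinite word $w$, let $w[i,j)$ be the product $w_i\cdots w_{j-1}$ in $M$.

\begin{definition}
A \emph{template} for $m\in M$ is an $\LTL$ formula $E_m(\alpha,\beta)$ with two extra atoms such that, however these are interpreted, it holds at $i$ if and only if there is a position $j\geq i$ with $w[i,j)=m$, with $\alpha$ true on $[i,j)$ and $\beta$ true at $j$.

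An ideal $I$ with $1\notin I$ \emph{has cost $(c,\lambda)$}, where $c\geq1$, if every $m\notin I$ has a template of length at most $\lambda$ with at most $c$ occurrences of $\alpha$ and $\beta$.
\end{definition}

The ideal $M\setminus\{1\}$ has constant cost: take $E_1=(\alpha\wedge1)\U\beta$, reading the letter $1$ as $\bot$ if $1\notin\Sigma$. We will shrink the ideal in two ways. The first follows Sch\"utzenberger's description of an element by a prefix, a suffix and forbidden factors \cite{Schutz}.

\begin{lemma}\label{LemLayer}
Let $I$ have cost $(c,\lambda)$. Then the ideal obtained by removing its $\leq_{\mathcal J}$-maximal elements has cost $(\mu^{O(1)}c,\mu^{O(1)}\lambda)$.
\end{lemma}

\begin{proof}
Let $m$ be maximal in $I$ and let $J$ be its $\mathcal J$-class. Then $K=I\setminus J$ is an ideal. With $a,b$ ranging over $\Sigma$ and $x$ over $M\setminus I$, put
\begin{align*}
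\mathsf{Pre}&=\bigvee_{xb\gR m}E_x(\top,b),\\
\mathsf{Suf}&=\bigvee_{ax\gL m}\big(\alpha\wedge a\wedge\X E_x(\alpha,\beta)\big),\\
\mathsf{Bad}&=\bigvee_{a\in K}a\ \vee\bigvee_{axb\in K}\big(a\wedge\X E_x(\top,b)\big),\\
E_m(\alpha,\beta)&=\mathsf{Pre}\wedge\big((\alpha\wedge\neg\mathsf{Bad})\U\mathsf{Suf}\big).
\end{align*}
The cost is as stated, so it remains to check correctness.

Suppose that $j$ is as in the definition of a template. The shortest prefix of $[i,j)$ with product in $I$ has product in $J$, so it witnesses $\mathsf{Pre}$ by (F1). In the same way, $\mathsf{Suf}$ holds at the start $t$ of the shortest suffix of $[i,j)$ with product in $I$. Suppose that $\mathsf{Bad}$ holds at some position of $[i,t)$. No factor of $[i,j)$ has product in $K$, so the witness has the form $axb$ with $b$ at position $j$ or later. But then the middle factor contains $[t,j)$, contradicting $x\notin I$.

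Conversely, let $E_m(\alpha,\beta)$ hold at $i$, with the Until fulfilled at $t$ and $\mathsf{Suf}$ witnessed by $j>t$. Then $\alpha$ holds on $[i,j)$, $\beta$ holds at $j$, and $w[t,j)\gL m$. Thus $y=w[i,j)$ lies in $I$. Suppose that $y\in K$, and take a shortest factor of $[i,j)$ with product in $K$. It starts before $t$, so $\mathsf{Bad}$ fails at its start. Hence it is not a single letter, and its product is $axb$ with $x\in I$. By minimality, $x$, $ax$ and $xb$ lie in $J$. Then (F1) gives $ax\gL x$, so $axb\gL xb$, which contradicts $axb\in K$.

Therefore $y\in J$, and $y\gL m$ by (F1). The prefix witnessing $\mathsf{Pre}$ is the shortest one from $i$ with product in $I$. It is thus a prefix of $[i,j)$, and $y\gR m$ by (F1). By (F2), $y=m$.
\end{proof}

The second way removes arbitrarily many $\mathcal J$-classes at once.

\begin{lemma}\label{LemNil}
Let $I$ have cost $(c,\lambda)$, and let $I'$ be the ideal generated by the idempotents of $I$. Then $I'$ has cost $(\mu^{O(1)}c,\mu^{O(\log\mu)}c\lambda)$.
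\end{lemma}

\begin{proof}
Any product of $\mu$ elements of $I$ lies in $I'$. Indeed, two of its $\mu+1$ partial products coincide, so one of them satisfies $y=yx$ with $x\in I$. Then $y=ye$ for an idempotent power $e$ of $x$, and $y\in I'$.

Call $t$ a \emph{landmark} if there is a position $j>t$ with $w[t,j)\in I$ and $w[t+1,j)\notin I$. Landmarks are defined by
\[\mathsf L=\bigvee_{x\notin I,\ ax\in I}\big(a\wedge\X E_x(\top,\top)\big).\]
If $w[i,j)\in I$, then $[i,j)$ contains a landmark, namely the start of its shortest suffix with product in $I$.

On the other hand, if $w[i,j)\notin I$, then $[i,j)$ contains at most $\mu$ landmarks. Otherwise two of them, $t<t'$, satisfy $w[t,j)=w[t',j)$. Let $j'$ witness that $t$ is a landmark. Since $w[t,j)\notin I$, we have $j'>j$, and so $w[t',j')=w[t,j')\in I$. This contradicts $w[t+1,j')\notin I$.

It follows that if $w[i,j)\notin I'$, then $[i,j)$ contains $p<\mu(\mu+1)$ landmarks, since otherwise it splits into $\mu$ intervals with products in $I$. Cut the word from $i$ onwards into \emph{pieces} by cutting just after each landmark. Then $[i,j)$ consists of the first $p$ pieces and a remainder without landmarks, whose product is outside $I$. Put
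\begin{align*}
\mathsf{Skip}_\alpha(\theta)&=(\alpha\wedge\neg\mathsf L)\U(\alpha\wedge\mathsf L\wedge\X\theta),\\
\mathsf{Piece}_y&=\bigvee_{x\notin I,\ xa=y}E_x(\neg\mathsf L,\mathsf L\wedge a).
\end{align*}
The first formula says that the first piece exists, that $\alpha$ holds on it, and that $\theta$ holds just after it. Note that $\theta$ occurs only once. The second says that the first piece exists and has product $y$. Hence $\mathsf{Skip}_\top^{r-1}(\mathsf{Piece}_y)$ says the same of the $r$-th piece, and it has length $\mu^{O(1)}c\lambda$ for $r<\mu(\mu+1)$.

Let $\mathsf{Prod}_{p,y}$ say that the first $p$ pieces exist and have product $y$; for $p=0$ this is a constant. We build it by splitting the range of pieces in half, taking a disjunction over the products of the two halves, and recursing. This uses at most $(2\mu^2)^{\lceil\log_2p\rceil}=\mu^{O(\log\mu)}$ formulas about single pieces. For $m\notin I'$, we may now take
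\[E_m(\alpha,\beta)=\bigvee_{p<\mu(\mu+1)}\ \bigvee_{x\notin I,\ yx=m}\Big(\mathsf{Prod}_{p,y}\wedge\mathsf{Skip}_\alpha^p\big(E_x(\alpha,\beta)\big)\Big).\]
Since $\alpha$ and $\beta$ occur in neither $\mathsf L$ nor $\mathsf{Prod}_{p,y}$, the cost is as stated.
\end{proof}

\begin{proposition}\label{PropMonoid}
Every $m\in M$ has a template of length $\mu^{O(\ell(\ell+\log\mu))}$, where $\ell=\ell(M)$.
\end{proposition}

\begin{proof}
Start with $M\setminus\{1\}$. In each round, pass from $I$ to $I'$ by Lemma \ref{LemNil}, and from $I'$ to an ideal $I''$ by Lemma \ref{LemLayer}. Every element of $I''$ is strictly below an element of $I'$, hence strictly below an idempotent of $I$. So the longest chain of idempotents in the ideal shrinks in each round. A non-empty ideal contains an idempotent, so we reach the empty ideal within $\ell$ rounds. Throughout we have $c\leq\mu^{O(\ell)}$, and each round multiplies the length by $\mu^{O(\ell+\log\mu)}$.
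\end{proof}

\subsection{The main theorem}

We can now put the bounds together.

\begin{theorem}\label{TheoMain}
The following hold for $n\geq3$, both on finite and on infinite words.
\begin{enumerate}
\item There is a counter-free deterministic automaton with $n$ states over two letters for which every equivalent formula of $\LTL^+$ has length at least $2^{n-3}$.
\item Every counter-free deterministic automaton with $n$ states is equivalent to an $\LTL$ formula of depth $O(n^2)$ and length $|\Sigma|\cdot2^{O(n^2\log n)}$.
\item Every aperiodic nondeterministic automaton with $n$ states, and in particular every counter-free one, is equivalent to an $\LTL$ formula of length $|\Sigma|\cdot2^{O(n^6)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two items follow from Theorems \ref{TheoLower} and \ref{TheoDet}. For the third, associate with each letter a relation on $Q\times\{0,1\}$. A transition from $p$ to $q$ relates $(p,\varepsilon)$ to $(q,\varepsilon)$ for both values of $\varepsilon$, and also $(p,0)$ to $(q,1)$ if $q$ is accepting. Let $M$ be the monoid generated by these relations.

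This monoid is aperiodic. Suppose that $u^k$ and $u^{k+1}$ induce the same relation on $Q$. A path labelled $u^j$ with $j>2k$ has $k$ consecutive copies of $u$ on which the second coordinate is constant, so it can be lengthened by one copy. Thus the relations induced by $u^j$ eventually increase, and they stabilize.

We have $\mu\leq2^{4n^2}$, and $\ell(M)=O(n^2)$ by Theorem \ref{TheoJecker}. Proposition \ref{PropMonoid} gives templates of length $2^{O(n^6)}$. Replacing each generator of $M$ by the disjunction of the letters inducing it costs a factor $O(|\Sigma|)$.

\medskip\noindent{\sc Finite words.} Take the disjunction of $E_x(\top,a\wedge\neg\X\top)$ over all $x$ and $a$ such that $xa$ relates an initial state to a final state, with second coordinates $0$.

\medskip\noindent{\sc Infinite words.} We use the standard method of conjugate linked pairs \cite{PP}. Say that a word has \emph{type} $(s,e)$, where $e$ is idempotent, if it splits into non-empty factors with products $s,e,e,\ldots$. By Ramsey's theorem, every infinite word has a type with $se=s$. The relation of a factor records which states it connects, and whether it can do so through an accepting state. So words with a common type are all accepted or all rejected. Put
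\[\mathsf{Loop}_e=\G\F E_e(\top,\top)\wedge\bigwedge_{x\,:\,e\notin xM}\neg E_x(\top,\top),\]
and take the disjunction of $E_s(\top,\mathsf{Loop}_e)$ over the types $(s,e)$ of accepted words. Every accepted word satisfies this formula.

Conversely, suppose that $w$ has a prefix with product $s$ followed by a suffix satisfying $\mathsf{Loop}_e$, for such a pair $(s,e)$. Let the suffix have type $(x,f)$ with $xf=x$. The two conjuncts of $\mathsf{Loop}_e$ give $f\leq_{\mathcal J}e$ and $e\leq_{\mathcal R}x$, and we also have $x\leq_{\mathcal L}f$. So all three elements are $\mathcal J$-equivalent, and (F1) yields $x\gR e$ and $x\gL f$. In particular $ex=x$. Write $e=xz$ and $f=z'x$, and put $y=fz$. Then
\[xy=xz=e,\qquad yx=z'xzx=z'ex=f.\]
Choose non-empty words $u_s,u_x,u_y$ with products $s,x,y$. The word $u_s(u_xu_y)^\omega$ has type $(s,e)$, so it is accepted. It also has type $(sx,f)$, as does $w$. Hence $w$ is accepted.
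\end{proof}

Alternation adds exactly one more exponential.

\begin{corollary}
Consider alternating automata with $n$ states, on finite words over two letters, whose languages are definable in $\LTL$. In the worst case, the shortest equivalent formula has length $2^{2^{\Theta(n)}}$.
\end{corollary}

\begin{proof}
The reversed language has a deterministic automaton with $O(2^n)$ states \cite{CKS}. It is first-order definable, so its minimal automaton is counter-free \cite{MP71}. Reverse the transitions of that automaton and apply item 3 of Theorem \ref{TheoMain}.

For the lower bound, the reversal of $D_{2^j-2}$ has a deterministic automaton with $2^j$ states, which we code by $j$ bits. Given a letter, each bit of the next state, and its negation, is a positive Boolean combination of the current bits and their negations. With these $2j$ literals and an initial state as states, we obtain an alternating automaton for $D_{2^j-2}$. By Theorem \ref{TheoLower}, this language needs length at least $2^{2^j-3}$.
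\end{proof}

\section{Concluding remarks}\label{SecConc}

Counter-free automata can be exponentially more succinct than temporal formulas, and one exponential always suffices to translate them. The gap already appears for a counter with a bounded range, and neither past operators nor additional Boolean connectives remove it. For deterministic automata it is not caused by deep nesting, since quadratic depth is enough.

We have not determined the polynomial in the exponent. For deterministic automata over a fixed alphabet of at least two letters, the logarithm of the worst-case length lies between $n-3$ and $O(n^2\log n)$, and for nondeterministic ones between $n-3$ and $O(n^6)$. Our second translation can produce formulas of exponential depth, and we do not know whether this is necessary.

Two further questions concern the shape of the formulas. The translation of \cite{BLS} respects the safety--progress hierarchy, so that, for instance, safety automata become syntactically safe formulas. Ours do not, and it is open whether this can be achieved at singly exponential cost. Finally, one may count each repeated subformula only once. Proposition \ref{PropDyck} shows that our examples are easy under that measure, and Remark \ref{RemDAG} shows that finding hard deterministic examples on finite words would require a new circuit lower bound.

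\end{document}
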